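\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand\R{\mathbb R}
\newcommand\cL{\mathcal L}
\newcommand\cK{\mathcal K}
\newcommand\cH{\mathcal H}
\newcommand\cN{\mathcal N}
\newcommand\cB{\mathcal B}
\newcommand\cF{\mathcal F}
\newcommand\cE{\mathcal E}
\newcommand\p{\partial}
\newcommand\eps{\varepsilon}
\newcommand\ip[2]{\langle #1,#2\rangle}
\DeclareMathOperator\sech{sech}
\DeclareMathOperator\diver{div}
\DeclareMathOperator\diag{diag}
\DeclareMathOperator\sgn{sgn}
\let\Re\undefined\DeclareMathOperator\Re{Re}

\title{Instability of moving Walker walls and anomalous scaling\\ for Bloch walls in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the stability of Walker's planar domain walls for the three dimensional Landau--Lifshitz--Gilbert equation with the exact, nonlocal stray field. Every moving wall between stable domains is linearly and nonlinearly unstable, however weak the driving field. The Bloch wall at rest is asymptotically stable. Its perturbations decay as $t^{-5/4}$ and spread over distances $t^{1/2}$ and $t^{3/4}$ in the two directions along the wall.
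\end{abstract}

\section{Introduction}

The Landau--Lifshitz--Gilbert equation governs the magnetization $m:\R^3\to\mathbb S^2$ of a ferromagnet. For a uniaxial material with easy axis $e_3$, placed in a constant field $He_3$, it reads
\begin{align}
\alpha\,\p_tm+m\times\p_tm&=h-(h\cdot m)m,\label{LLG}\\
h&=\Delta m+(m_3+H)e_3-\kappa\nabla\phi,\qquad \Delta\phi=\diver m .\label{heff}
\end{align}
Here $\alpha>0$ is the damping and $\kappa>0$ is the strength of the stray field $-\nabla\phi$ relative to the anisotropy. The states $m=\pm e_3$ are the magnetic domains. Both are strictly stable when $|H|<1$, and one of them is unstable when $|H|>1$. We assume $|H|<1$ throughout.

Write points of $\R^3$ as $(x,y)$, with $x\in\R$ and $y=(y_2,y_3)$. For functions of $x$ alone the stray field is local: $\nabla\phi=m_1e_1$. Walker \cite{SW} found in this class the exact travelling waves $m=M(x-vt)$, where
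\begin{equation}\label{walker}
M=S\,(\sin\psi,\cos\psi,0)+Te_3,\qquad S=\sech\beta x,\quad T=\tanh\beta x,
\end{equation}
\begin{equation}\label{param}
\beta=\sqrt{1+\kappa\sin^2\psi},\qquad \beta v=\kappa\sin\psi\cos\psi,\qquad H=-\alpha\beta v .
\end{equation}
They exist up to the breakdown field $|H|=\alpha\kappa/2$ and are the standard description of a driven domain wall. For $\sin\psi=0$ one gets the Bloch wall of Landau and Lifshitz \cite{LL}, which is at rest.

Stability of walls is well studied in one dimension; see \cite{CL,Tak,CI} for the damped equation and \cite{IMS} for an undamped one. A one dimensional instability above a critical field is discussed in \cite{HW}. In three dimensions Carbou \cite{Car} proved that the static wall is stable when the stray field is replaced by a simplified, local expression. In the physical literature the normal modes of a slowly moving wall were computed in \cite{Thi}, and the corrugation of a moving wall is associated with a negative differential mobility \cite{MS,Kho}, which does not occur on the slow branch of \eqref{param}. For recent work on thin films see \cite{PRK}. We know of no earlier theorem on the nonlinear stability or instability of any of the walls \eqref{walker} under three dimensional perturbations with the true stray field.

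We answer this question for all of them. For $m=M+w$ with $w\in L^2(\R^3)$ the stray field is given by
\[
\nabla\phi=M_1e_1+Nw,\qquad N=\nabla\Delta^{-1}\diver .
\]
Initial data are measured in the norm
\[
\|w\|_X=\|(1+|y|^2)w\|_{H^4(\R^3)},
\]
and the class of solutions is specified in Section~\ref{s:proof}. Our main result covers every wall with $v\ne0$.

\begin{theorem}\label{t:unst}
Let $\alpha,\kappa>0$, $|H|<1$ and $\sin\psi\neq0$. There is $\eps_0>0$ with the following property. For every $\delta>0$ there are an initial datum $m_0:\R^3\to\mathbb S^2$ with $\|m_0-M\|_X\le\delta$ and a time $t_*$ such that the solution of \eqref{LLG} exists on $[0,t_*]$ and
\[
\sup_{x,y}|m(x,y,t_*)-\tilde M(x)|\ge\eps_0
\]
for every function $\tilde M$ of $x$ alone, in particular for every translate of $M$.
\end{theorem}

The walls with $\psi=0$ and $\psi=\pi$ remain. They are exchanged by the symmetry $y_3\to-y_3$, $m\to(-m_1,-m_2,m_3)$. For $K=(K_2,K_3)$ put
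\begin{equation}\label{G}
\hat G_*(K)=\exp\Bigl[-\frac1\alpha\Bigl(K_2^2+\frac{\kappa}{1+\kappa}\frac{K_3^2}{|K_2|}\Bigr)\Bigr],\qquad
G_*(y)=\int e^{iK\cdot y}\,\hat G_*(K)\frac{dK}{(2\pi)^2},
\end{equation}
and $G(y,t)=t^{-5/4}G_*(y_2/t^{1/2},\,y_3/t^{3/4})$.

\begin{theorem}\label{t:st}
Let $\alpha,\kappa>0$ and $\psi=0$, so that $H=v=0$. If $m_0:\R^3\to\mathbb S^2$ and $\delta=\|m_0-M\|_X$ is small enough, then \eqref{LLG} has a unique global solution, and $\sup|m(t)-M|\le C\delta(1+t)^{-5/4}$. Moreover
\begin{equation}\label{asy}
m(x,y,t)=M(x)+Q\,M'(x)\,G(y,t)+o(t^{-5/4})
\end{equation}
uniformly in $(x,y)$ as $t\to\infty$, where
\[
Q=\frac12\int_{\R^3}(m_0-M)\cdot(M'-\alpha^{-1}Se_1)+O(\delta^2).
\]
\end{theorem}

\begin{remark}
Thus a wall \eqref{walker} is stable if and only if it is the Bloch wall at rest. The instability of a moving wall has no threshold in $H$. It is present at arbitrarily long wavelengths (Proposition~\ref{p:long}) and is caused by the nonlocality of $N$. It concerns the infinite medium; we make no claim about finite samples or about the state that the wall finally reaches.
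\end{remark}

\begin{remark}
Formula \eqref{asy} says that the Bloch wall is displaced by $-QG(y,t)$. Ordinary diffusion along the wall would give the rate $t^{-1}$. The faster rate comes from the magnetic charge of a wall that is tilted against the easy axis. The factor $1+\kappa$ in \eqref{G} is the transverse permeability of the domains, known as the $\mu^*$ effect \cite{HS}.
\end{remark}

Section~\ref{s:lin} turns \eqref{LLG} into a semilinear equation and states two lemmas on its linear part. Section~\ref{s:proof} deduces both theorems from them. The unstable eigenvalue is constructed in Sections~\ref{s:planar} and~\ref{s:long}, and the two lemmas are proved in Sections~\ref{s:max} and~\ref{s:semi}.

\section{Linearization}\label{s:lin}

From now on $x$ stands for $x-vt$. The vectors
\[
e_\theta=-T(\sin\psi,\cos\psi,0)+Se_3,\qquad e_\varphi=(\cos\psi,-\sin\psi,0)=M\times e_\theta
\]
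span the tangent plane at $M$, and $M'=\beta Se_\theta$. We identify a tangent field $u=u_\theta e_\theta+u_\varphi e_\varphi$ with the pair $(u_\theta,u_\varphi)$, and derivatives act on this pair. Cartesian components are written $u_j=u\cdot e_j$. Let $P$ be the projection on the tangent plane and $Ju=M\times u=(-u_\varphi,u_\theta)$.

As in \cite{IMS} we use stereographic coordinates in this frame:
\begin{equation}\label{stereo}
m=\frac{u+(1-|u|^2/4)M}{1+|u|^2/4}.
\end{equation}
These coordinates are conformal, so $m\times$ acts as $J$ for every $u$. Hence the only second order term in \eqref{LLG} is $\Delta u$, and
\begin{equation}\label{eq}
\p_tu=\cL u+\cN(u),\qquad \cL=-(\alpha+J)^{-1}\cK,\qquad \cK=\cH-v(\alpha+J)\p_x .
\end{equation}
At $m=M$ one has $h\cdot M=1+HT-2\beta^2S^2$, and $Pe_\theta''=-\beta^2S^2e_\theta$. This gives the self-adjoint operator
\begin{equation}\label{H}
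\cH=-\Delta+1+HT-S^2\diag(1+\beta^2,\,2\beta^2)+\kappa PN .
\end{equation}
The remainder $\cN$ vanishes to second order at $u=0$. It is a finite sum of products of three kinds of factors: functions of $u$ that are analytic at $0$, at most two first derivatives of $u$, and $N$ applied to an analytic function of $u$ that vanishes at $0$. The coefficients are functions of $x$ that are bounded with all their derivatives.

We take the Fourier transform $\hat u(x,k)=\int e^{-ik\cdot y}u\,dy$ along the wall. Then $\cL,\cK,\cH,N$ become operators $\cL_k,\cK_k,\cH_k,N_k$ on $L^2(\R)$. The norm of this space is written $\|\cdot\|$, and $\ip\cdot\cdot$ is linear in the first argument. The symbol of $N_k$ is the orthogonal projection on the vector $(\xi,k)$, so $N_0=e_1\otimes e_1$. The family $N_k$ is strongly continuous, but it is not norm continuous at $k=0$. With
\[
A=\p_x+\beta T,\qquad A^*=-\p_x+\beta T,
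\]
the relations \eqref{param} give
\begin{equation}\label{K0}
\cK_0=\begin{pmatrix}(A^*-\alpha v)A&-vA^*\\-vA&(A^*-\alpha v)A+\kappa\cos2\psi\end{pmatrix}.
\end{equation}
Since $AS=0$ we have $\cK_0M'=0$. Since $AA^*=-\p_x^2+\beta^2$ we have $A^*A\ge\beta^2$ on the orthogonal complement of $S$.

Put $\|f\|_{j,k}=\|(1+|k|^2-\p_x^2)^{j/2}f\|$. The operator $\cL_k$ differs from $(\alpha+J)^{-1}(\p_x^2-|k|^2)$ by terms bounded by $C\|\cdot\|_{1,k}$. Therefore $\cL$ is sectorial, and so is $\cL_k$, uniformly in $k$ (see \cite[Ch.~1]{Hen}). In particular
\begin{equation}\label{short}
\|e^{t\cL_k}f\|_{j,k}\le Ct^{-(j-i)/2}\|f\|_{i,k},\qquad 0\le i\le j\le2,\quad 0<t\le1 .
\end{equation}

The following picture motivates the linear analysis, although no proof relies on it. A wall displaced by $q(y)$ carries a magnetic charge proportional to $\p_{y_3}q$. At the wall, this charge produces a tangential field proportional to $-k\,k_3\hat q/|k|$. The $e_3$ component of the field pushes the wall back. The $e_2$ component changes the width of the wall, and so changes the speed of a driven wall (compare \cite{GLRSS}). To first order in $k$ the growth rate is therefore a multiple of
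\begin{equation}\label{heur}
-k_3(I_2k_2+I_3k_3)/|k|,
\end{equation}
where $I_j$ measures the response of the speed to a uniform field along $e_j$. If $I_2\ne0$, this expression takes both signs. We shall prove that $I_2\neq0$ for every moving wall. The outcome is the first lemma.

\begin{lemma}\label{l:unst}
Let $\sin\psi\ne0$. There are $k_*\in\R^2$ and an eigenvalue $\lambda_*$ of $\cL_{k_*}$ with $\Lambda:=\Re\lambda_*>0$ and with an eigenfunction $u_*\in H^\infty(\R)$, such that
\begin{align}
\|e^{t\cL_k}\|&\le C_\eta e^{(\Lambda+\eta)t}&&\text{for all $\eta>0$, $t\ge0$ and a.e.\ $k$},\label{grow}\\
\|(\cL_k-\lambda_*)u_*\|_{1,k}&\le C|k-k_*|^{1/2}&&\text{for }|k-k_*|\le1 .\label{holder}
\end{align}
\end{lemma}

For the Bloch wall $I_2=0$, and \eqref{heur} is a damping. It has to be combined with the surface tension, which is of order $|k|^2$. Define
\[
\gamma(k)=|k|^2+k_3^2/|k|,\qquad \ell(f)=\frac12\int_\R S\,(f_\theta-\alpha^{-1}f_\varphi)\,dx .
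\]

\begin{lemma}\label{l:st}
Let $\psi=0$.

{\rm(a)} For $k\ne0$ and $t\ge0$ we have $\|e^{t\cL_k}\|+t\|\cL_ke^{t\cL_k}\|\le Ce^{-c\gamma(k)t}$.

{\rm(b)} Fix $f\in L^2(\R)$ and $K$ with $K_2\neq0$, and let $k=(t^{-1/2}K_2,\,t^{-3/4}K_3)$. Then $e^{t\cL_k}f\to\hat G_*(K)\,\ell(f)M'$ in $H^1(\R)$ as $t\to\infty$.
\end{lemma}

\section{Proof of the Theorems}\label{s:proof}

We estimate the nonlinear terms as convolutions in $k$, as was done for Cahn--Hilliard fronts in \cite{KKT}. For $1\le p\le\infty$ let $|u|_{j,p}$ be the $L^p(dk)$ norm of $\|\hat u(\cdot,k)\|_{j,k}$. Then
\[
\sup|u|\le C|u|_{1,1},\qquad |u|_{2,1}+|u|_{2,2}+|u|_{2,\infty}\le C\|u\|_X,
\]
and $\hat u$ is continuous in $k$ when $\|u\|_X<\infty$. By \eqref{stereo}, $\|u\|_X$ and $\|m-M\|_X$ are comparable when one of them is small.

\begin{lemma}\label{l:N}
There is $\delta_0>0$ such that $|u|_{2,1}\le\delta_0$ implies
\begin{equation}\label{N}
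|\cN(u)|_{1,p}\le C|u|_{2,1}|u|_{2,p}\quad(p=1,2),\qquad |\cN(u)|_{1,\infty}\le C|u|_{2,2}^2,
\end{equation}
together with the corresponding Lipschitz bounds. If $|u|_{2,2}<\infty$, then $\widehat{\cN(u)}$ is a continuous function of $k$ with values in $L^2(\R)$.
\end{lemma}

\begin{proof}
Since $H^1(\R)\subset L^\infty$, we have $\|fg\|_{1,k+k'}\le C\|f\|_{1,k}\|g\|_{1,k'}$. Young's inequality in $k$ then gives
\[
|uw|_{1,p}\le C|u|_{1,1}|w|_{1,p},\qquad |uw|_{1,\infty}\le C|u|_{1,2}|w|_{1,2}.
\]
The operator $N$ and the coefficients are bounded in these norms, and $|\nabla u|_{1,p}\le|u|_{2,p}$. Expanding the analytic functions in power series proves the bounds. Continuity holds because a convolution of two $L^2$ functions is continuous and $N_k$ is strongly continuous.
\end{proof}

By a solution we mean a solution of
\begin{equation}\label{duh}
u(t)=e^{t\cL}u_0+\int_0^te^{(t-s)\cL}\cN(u(s))\,ds
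\end{equation}
that is continuous in $t$ for the norm $|\cdot|_{2,1}+|\cdot|_{2,2}$. By \eqref{short}, \eqref{N} and the contraction mapping principle, there is a unique local solution. It continues as long as $|u|_{2,1}<\delta_0$. It is smooth for $t>0$ by parabolic regularity.

\begin{proof}[Proof of Theorem~\ref{t:unst}]
We follow a wave packet until it has grown to a fixed size, in the spirit of \cite{Gre}. Normalize $u_*$ so that one of its components equals $1$ at some point $x_0$. Choose $\chi$ with $\chi(0)=1$ and with $\hat\chi$ smooth and supported in the unit disc. Put $\eta=\Lambda/13$. For small $\eps$ and large $t_*$ let
\[
\varrho=e^{-4\eta t_*},\qquad g(t)=\eps e^{\Lambda(t-t_*)},\qquad
U=\eps\Re\bigl(e^{\lambda_*(t-t_*)+ik_*\cdot y}\chi(\varrho y)\,u_*(x)\bigr).
\]
The $L^1$ norm of the Fourier transform of $\chi(\varrho y)$ does not depend on $\varrho$. Hence, using \eqref{holder},
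\[
|U(t)|_{2,1}\le Cg(t),\qquad |(\p_t-\cL)U(t)|_{1,1}\le C\varrho^{1/2}g(t).
\]
Solve \eqref{duh} with $u_0=U(0)$. Then
\[
\|u_0\|_X\le C\eps e^{-\Lambda t_*}\varrho^{-3}=C\eps e^{-\eta t_*},
\]
which tends to $0$ as $t_*\to\infty$.

Let $w=u-U$. As long as $t\le t_*$ and $|w|_{2,1}\le g$, the bounds \eqref{short}, \eqref{grow} and \eqref{N} give
\begin{align*}
|w(t)|_{2,1}&\le C\int_0^t\bigl(1+(t-s)^{-1/2}\bigr)e^{(\Lambda+\eta)(t-s)}\bigl(\varrho^{1/2}g(s)+g(s)^2\bigr)\,ds\\
&\le C\bigl(e^{-\eta t_*}+\eps\bigr)g(t),
\end{align*}
with $C$ independent of $\eps$ and $t_*$. Fix $\eps$ small. For all large $t_*$ a continuity argument shows that the solution exists on $[0,t_*]$ and that $\sup|w(t_*)|\le\eps/2$. Thus $|u(x_0,0,t_*)|\ge\eps/2$, and $\sup|m(t_*)-M|\ge\eps/4$.

Finally, $u(x,y,t_*)\to0$ as $|y|\to\infty$ by the Riemann--Lebesgue lemma. So $\sup|M-\tilde M|\le\sup|m(t_*)-\tilde M|$ for every function $\tilde M$ of $x$ alone. The triangle inequality gives the theorem with $\eps_0=\eps/8$.
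\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:st}]
By Young's inequality, $\gamma(k)\ge c(k_2^2+|k_3|^{4/3})$. So Lemma~\ref{l:st}(a) and \eqref{short} give, for $p=1,2$,
\[
|e^{t\cL}f|_{2,p}\le C(1+t^{-1/2})|f|_{1,p},\qquad
|e^{t\cL}f|_{2,p}\le Ct^{-5/(4p)}|f|_{1,\infty}\quad(t\ge1).
\]
Let $Z(t)=\sup_{s\le t}\max_{p=1,2}(1+s)^{5/(4p)}|u(s)|_{2,p}$. By \eqref{N}, for $s\le t$,
\[
|\cN(u(s))|_{1,\infty}\le CZ^2(1+s)^{-5/4},\qquad |\cN(u(s))|_{1,p}\le CZ^2(1+s)^{-5/4-5/(4p)} .
\]
For $t\le2$ we get $Z\le C\delta+CZ^2$ directly from \eqref{short}. For $t\ge2$ we split the integral in \eqref{duh} at $t/2$. In the norm $|\cdot|_{2,p}$ the first part is at most $CZ^2t^{-5/(4p)}$, because $(1+s)^{-5/4}$ is integrable. The second part is at most $CZ^2t^{-5/(4p)-1/4}$. Hence $Z\le C\delta+CZ^2$ for all $t$, so the solution is global and $Z\le C\delta$.

Now suppose that $\|\hat f(\cdot,k)\|$ is bounded and that $\hat f$ is continuous at $k=0$. In the Fourier integral for $e^{t\cL}f$ substitute $k=(t^{-1/2}K_2,t^{-3/4}K_3)$. The $H^1(\R)$ norm of the integrand is dominated by $C\exp[-c(K_2^2+|K_3|^{4/3})]$. Lemma~\ref{l:st}(b) and dominated convergence give
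\[
t^{5/4}\sup\bigl|e^{t\cL}f-\ell(\hat f(\cdot,0))\,M'G(\cdot,t)\bigr|\to0 .
\]
For fixed $s$ the same holds with $e^{(t-s)\cL}$ in place of $e^{t\cL}$, since $t^{5/4}\sup|G(\cdot,t-s)-G(\cdot,t)|\to0$. Apply this to $u_0$ and to each $\cN(u(s))$. Use dominated convergence on $s\le t/2$, and recall that $s\ge t/2$ contributes $O(t^{-3/2})$. As $m-M=u+O(|u|^2)$, we obtain \eqref{asy} with
\[
Q=\ell(\hat u_0(\cdot,0))+\int_0^\infty\ell\bigl(\widehat{\cN(u(s))}(\cdot,0)\bigr)\,ds .
\]
The integral is $O(\delta^2)$. Also $u_0=P(m_0-M)+O(|m_0-M|^2)$, which gives the stated formula for $Q$.
\end{proof}

\section{The spectrum: planar perturbations}\label{s:planar}

In this section and the next, $v\ne0$. The coefficients of the ordinary differential operator $\cK_0+\lambda(\alpha+J)$ converge at the rate $e^{-\beta|x|}$ as $x\to\pm\infty$. The limits act on vectors orthogonal to $e_3$ and have the symbols
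\[
\cH^\pm+z(\alpha+J),\qquad \cH^\pm=\xi^2+1\pm H+\kappa\,e_1\otimes e_1>0,\qquad z=\lambda-iv\xi .
\]
These matrices are invertible for $\Re\lambda\ge0$ and $\xi\in\R$. Indeed, if $u$ is in the kernel, pairing with $zu$ gives $\Re z\,\ip{\cH^\pm u}u+\alpha|zu|^2=0$. Thus $zu=0$, and then $u=0$.

We use the standard consequences of this hyperbolicity (see \cite[Sect.~3]{San}). For $\Re\lambda\ge0$ the operator $\cK_0+\lambda(\alpha+J):H^2\to L^2$ is Fredholm. Its index is zero, since it is invertible for large real $\lambda$, and the points where it is not invertible are isolated. The $L^2$ solutions of the homogeneous equation and of its adjoint decay exponentially. The index, kernel and cokernel of $\cK_0$ are unchanged in the spaces $H^j_\eta$, $L^2_\eta$ with weight $e^{\eta|x|}$, if $\eta>0$ is small.

\begin{proposition}\label{p:I2}
The kernel of $\cK_0$ is spanned by $M'$. Let $l$ be a real function with $\|l\|=1$ that spans the kernel of $\cK_0^*$, and put $I_j=\int l\cdot e_j\,dx$. Then $I_2\ne0$.
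\end{proposition}

We have no closed formula for $l$. Instead we show that $\cK_0u=Pe_2$ has no solution with finite limits at $\pm\infty$. This reduces to the following lemma, in which $S=\sech x$ and $T=\tanh x$.

\begin{lemma}\label{l:ode}
Let $0<a<1$, $a<b\le d$ and $0<\tau<(1-a)(b-a)$. For $\vartheta\geq0$ put $\Sigma=\vartheta(d-aT)$, and consider real solutions of
\begin{equation}\label{sys}
-f''-af'+(b-aT)f=\zeta+\Sigma,\qquad -\zeta'+(T-a)\zeta=\tau f .
\end{equation}
Suppose that $f$ and $\zeta$ have finite limits at $\pm\infty$ and that $f',f'',\zeta'$ tend to zero there. Then $\vartheta=0$ and $f=\zeta=0$.
\end{lemma}

\begin{proof}
The vector $Y=(f,f',-\zeta)$ solves
\begin{equation}\label{coop}
Y'=\begin{pmatrix}0&1&0\\b-aT&-a&1\\\tau&0&T-a\end{pmatrix}Y-\begin{pmatrix}0\\\Sigma\\0\end{pmatrix}.
\end{equation}
The off-diagonal entries are nonnegative and $\Sigma\ge0$. Hence, if all components of $Y$ are $\le0$ at some point, they stay so for larger $x$. The limits of the solution satisfy
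\begin{equation}\label{lim}
\Bigl(b\mp a-\frac{\tau}{\pm1-a}\Bigr)f(\pm\infty)=\Sigma(\pm\infty),\qquad \zeta(\pm\infty)=\frac{\tau f(\pm\infty)}{\pm1-a},
\end{equation}
and the bracket is positive for both signs.

\emph{The case $\vartheta=0$.} By \eqref{lim}, $Y\to0$ at both ends. At $-\infty$ the characteristic polynomial of \eqref{coop} is
\[
(z+1+a)(z^2+az-b-a)-\tau .
\]
On the imaginary axis the product has modulus at least $(1+a)(b+a)>\tau$. By Rouch\'e's theorem there is exactly one root $z$ in the closed right half plane. It is real and positive, and its eigenvector $(1,z,\tau/(z+1+a))$ has positive components. A nonzero solution that decays at $-\infty$ is asymptotically parallel to this vector. After a change of sign, $Y<0$ near $-\infty$. Then $f$ is negative there and nonincreasing on $\R$, so it cannot tend to $0$ at $+\infty$. Hence $Y=0$.

\emph{The case $\vartheta>0$.} By \eqref{lim}, $f(\pm\infty)>0$ and $\zeta(-\infty)<0<\zeta(+\infty)$. Let $x_1$ be the first zero of $\zeta$. Then $\zeta'(x_1)\ge0$, so $f(x_1)\le0$. We must have $f'(x_1)>0$, since otherwise $Y\le0$ on $[x_1,\infty)$, contrary to $f(+\infty)>0$. Therefore $f$ has a negative minimum over $(-\infty,x_1]$, attained at some $x_0<x_1$. Put
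\[
\Sigma_0=\vartheta(d-a)=\inf\Sigma,\qquad \Sigma_1=-(b-a)f(x_0)>0 .
\]
The first equation of \eqref{sys} at $x_0$ gives
\begin{equation}\label{z0}
-\zeta(x_0)\ge\Sigma_0+\Sigma_1 .
\end{equation}
The supremum of $f$ over $(-\infty,x_1]$ is positive, so it is attained at an interior point or at $-\infty$. At that point $(b-aT)f\le\Sigma$, because $\zeta\le0$. Since $d\ge b$, we have $\Sigma/(b-aT)\le\Sigma_0/(b-a)$. Using $\tau<(1-a)(b-a)$ we conclude that
\begin{equation}\label{fb}
-(1-a)\Sigma_1\le\tau f\le(1-a)\Sigma_0\qquad\text{on }(-\infty,x_1].
\end{equation}

Let $\rho$ be the probability density proportional to $e^{ax}S$, and let $F(x)=\int_{-\infty}^x\rho$. The second equation of \eqref{sys} says that $(\rho\zeta)'=-\tau\rho f$. Integrate this over $(-\infty,x_0)$ and over $(x_0,x_1)$, and use \eqref{z0} and \eqref{fb}. At $x_0$ we obtain
\[
\rho\,(\Sigma_0+\Sigma_1)\le(1-a)\Sigma_0F,\qquad \rho\,(\Sigma_0+\Sigma_1)\le(1-a)\Sigma_1(1-F).
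\]
Multiply these by $1-F$ and by $F$, respectively, and add. The result is $R(x_0)\le0$, where
\[
R=\rho-(1-a)F(1-F).
\]

We finish by showing that $R>0$ everywhere. We have $R(\pm\infty)=0$ and $R'=\rho\,\Xi$, where
\[
\Xi=a-T-(1-a)(1-2F),\qquad \Xi(-\infty)=2a,\qquad\Xi(+\infty)=0 .
\]
Moreover $\Xi'=S^2(c_0e^{ax}\cosh x-1)$ with a constant $c_0>0$. The function $e^{ax}\cosh x$ is strictly convex and tends to infinity at both ends. Since $\Xi(-\infty)>\Xi(+\infty)$, it follows that $\Xi$ first increases from $2a$, then decreases, and finally increases to $0$. So $\Xi$ changes sign exactly once, from positive to negative. Thus $R$ increases and then decreases, and $R>0$. This contradiction excludes $\vartheta>0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:I2}]
Use $\beta x$ as the variable, so that $A=\p+T$, and set
\[
\sigma_1=\frac{\kappa\sin^2\psi}{\beta^2},\qquad\sigma_2=\frac{\kappa\cos^2\psi}{\beta^2},\qquad \bar v=\frac v\beta,\qquad a=\alpha\bar v,\qquad A^\dagger=A^*-a .
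\]
By \eqref{param} we have $\bar v^2=\sigma_1\sigma_2$, $\tan\psi=\sigma_1/\bar v$ and $0<|a|=|H|/\beta^2<1-\sigma_1$. Also $Pe_2=-\cos\psi\,(T,\tan\psi)$. By \eqref{K0}, the equations $\cK_0u=0$ and $\cK_0u=Pe_2$ become, after multiplying $u$ by a constant,
\begin{equation}\label{forced}
A^\dagger Au_\theta-\bar vA^*u_\varphi=jT,\qquad
-\bar vAu_\theta+(A^\dagger A+\sigma_2-\sigma_1)u_\varphi=j\sigma_1/\bar v,
\end{equation}
with $j=0$ and $j=1$, respectively.

Put $p=\bar vu_\varphi+j$ and $g=Au_\theta-p$. Since $A1=A^*1=T$, the system \eqref{forced} turns into
\[
A^\dagger g=ap,\qquad (A^\dagger A+b-1)p-\sigma_1\sigma_2g=j(\sigma_2+A^\dagger T),
\]
where $b=(1-\sigma_1)(1+\sigma_2)$. Let
\[
\cB=AA^\dagger+b-1=-\p^2-a\p+b-aT .
\]
Eliminating $p$ gives $A^\dagger(\cB g-jaT)=a\sigma_2(\sigma_1g+j)$. So $f=\sigma_1g+j$ and $\zeta=\sigma_1(\cB g-jaT)$ satisfy
\[
\cB f=\zeta+j(1-\sigma_1)(1+\sigma_2-aT),\qquad A^\dagger\zeta=a\sigma_1\sigma_2f .
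\]
The reflection $x\to-x$ changes the sign of $a$ in this system, so we may assume $a>0$. The system is then \eqref{sys} with
\[
d=1+\sigma_2,\qquad \tau=a\sigma_1\sigma_2,\qquad \vartheta=j(1-\sigma_1).
\]
The hypotheses of Lemma~\ref{l:ode} hold, because $1-a>\sigma_1$ and $b-a>(1-\sigma_1)\sigma_2>a\sigma_2$.

If $u$ is a real element of the kernel of $\cK_0$, the lemma with $j=0$ gives $g=0$. Then $p=0$, so $u_\varphi=0$ and $Au_\theta=0$. Thus $u$ is a multiple of $M'$. As the index is zero, the kernel of $\cK_0^*$ is one dimensional too.

Suppose that $I_2=0$. Choose a smooth real $u_\infty$ that is equal, for large $\pm x$, to the constant solution of the limiting form of $\cK_0u=Pe_2$. Then $Pe_2-\cK_0u_\infty$ decays exponentially with all its derivatives, and its product with $l$ is $I_2=0$. Hence $\cK_0u=Pe_2$ has a real solution in $u_\infty+H^\infty$. This contradicts the lemma with $j=1$.
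\end{proof}

\section{The spectrum: long waves}\label{s:long}

\begin{proposition}\label{p:long}
Let $v\ne0$. There is a unit vector $(\omega_2,\omega_3)$ such that, for all small $\eps>0$, the operator $\cL_k$ with $k=\eps(\omega_2,\omega_3)$ has an eigenvalue with positive real part.
\end{proposition}

Since $N_k$ is not norm continuous, ordinary perturbation theory does not apply. We write the eigenvalue problem as a differential system that is analytic in $\eps$. We then separate its slowly decaying solutions by the far-field/core decomposition of Pogan and Scheel \cite{PS}.

\begin{proof}
\emph{The system.} Let $\omega=(0,\omega_2,\omega_3)$ be any unit vector. Let $\phi$ solve $\phi''-\eps^2\phi=(u_1)'+i\eps\,\omega\cdot u$, and put $B=\phi'-u_1$ and $\Phi=\eps\phi$. Then $N_ku=(u_1+B)e_1+i\Phi\omega$. So for $\eps>0$ the equation $\cL_ku=\lambda u$ is equivalent to $\cF U=0$, where $U=(u,B,\Phi)\in H^2\times H^1\times H^1$ and
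\begin{equation}\label{F}
\cF U=\begin{pmatrix}\bigl(\cK_0+\lambda(\alpha+J)+\eps^2\bigr)u+\kappa P(Be_1+i\Phi\omega)\\ B'-\eps(\Phi+i\omega\cdot u)\\ \Phi'-\eps(B+u_1)\end{pmatrix}.
\end{equation}

\emph{The far field.} Replace the coefficients of $\cF$ by their limits at $\pm\infty$, and look for solutions $e^{\eps\rho x}(u,B,1)$ with constant $u$ and $B$. For small $(\lambda,\eps)$ and bounded $\rho$, the first row determines $u$ analytically. The other two rows hold if
\begin{equation}\label{slow}
\rho B=1+i\omega\cdot u,\qquad \rho=B+u_1 .
\end{equation}
Put $\mu_\pm=1+\kappa/(1\pm H)$. At $\lambda=\eps=0$ the first row gives $B+u_1=B/\mu_\pm$ and $u_2=-i(\mu_\pm-1)\omega_2$. Then \eqref{slow} reads $\rho B=\mu_\pm\omega_2^2+\omega_3^2$, $\rho=B/\mu_\pm$. We take the solution
\[
B=\mp\nu_\pm,\qquad\rho=\mp\nu_\pm/\mu_\pm,\qquad \nu_\pm=\sqrt{\mu_\pm(\mu_\pm\omega_2^2+\omega_3^2)}>0 .
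\]
It is nondegenerate, so it extends analytically to small $(\lambda,\eps)$. We obtain solutions $e^{\eps\rho_\pm x}U_\pm$ of the limiting systems, which decay as $x\to\pm\infty$ when $\eps>0$.

\emph{Reduction.} Let $\chi_+$ be smooth, equal to $0$ for $x\le0$ and to $1$ for $x\ge1$, and let $\chi_-(x)=\chi_+(-x)$. Fix a small $\eta\in(0,\beta)$ and make the ansatz
\begin{equation}\label{ansatz}
U=W+\sum_\pm c_\pm\chi_\pm e^{\eps\rho_\pm x}U_\pm,\qquad W=(W_u,W_B,W_\Phi)\in H^2_\eta\times H^1_\eta\times H^1_\eta .
\end{equation}
The coefficients of $\cF$ converge at the rate $e^{-\beta|x|}$. Hence $(W,c_+,c_-)\mapsto\cF U$ is a bounded map into $L^2_\eta$ that depends analytically on $(\lambda,\eps)$ near $0$. Consider the linear problem
\begin{equation}\label{border}
\cF U=D\,(l,0,0),\qquad\ip{W_u}{M'}=\|M'\|^2
\end{equation}
for $(W,c_+,c_-,D)$, with $D\in\mathbb C$.

At $\lambda=\eps=0$ the operator in \eqref{border} is invertible. Indeed, the last two rows of $\cF$ are then $(B',\Phi')$. They map $(W_B,W_\Phi,c_+,c_-)$ bijectively onto $L^2_\eta\times L^2_\eta$, because $(-\nu_+,1)$ and $(\nu_-,1)$ are linearly independent. The first row and the normalization then determine $(W_u,D)$, by Proposition~\ref{p:I2}. So \eqref{border} has a unique solution for small $(\lambda,\eps)$, and this solution is analytic. At the origin it is $U=(M',0,0)$, $c_\pm=0$, $D=0$.

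If $\eps>0$ and $D(\lambda,\eps)=0$, then $U$ decays and $u\neq0$. In that case $\lambda$ is an eigenvalue of $\cL_k$.

\emph{Expansion.} At $\eps=0$ the functions $B$ and $\Phi$ are constant, which forces $c_\pm=0$ and $B=\Phi=0$. Thus $D(\lambda,0)$ is determined by $(\cK_0+\lambda(\alpha+J))W_u=Dl$ and the normalization. It is independent of $\omega$ and real for real $\lambda$. Its zeros are eigenvalues of $\cL_0$, so they are isolated. Hence
\[
D(\lambda,0)=d_n\lambda^n+O(\lambda^{n+1})\qquad\text{for some $n\ge1$ and some real $d_n\ne0$}.
\]

Let a dot denote $\p_\eps$ at the origin. The last two rows of \eqref{F} give
\[
\dot B'=i\omega\cdot M',\qquad \dot\Phi'=M_1',\qquad (\dot B,\dot\Phi)(\pm\infty)=\dot c_\pm(\mp\nu_\pm,1).
\]
Since $M(\pm\infty)=\pm e_3$, it follows that $\dot c_+=\dot c_-=:\dot c$ and
\[
\dot\Phi=M_1+\dot c,\qquad \dot B=\nu_-\dot c+i\omega\cdot(M+e_3),\qquad \dot c=-\frac{2i\omega_3}{\nu_++\nu_-}.
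\]
The first row gives $\cK_0\dot u+\kappa P(\dot Be_1+i\dot\Phi\omega)=\dot Dl$. Here $\dot u$ is bounded together with its derivatives and $l$ decays exponentially, so
\[
\dot D=\kappa\int\bigl(\dot B\,l\cdot e_1+i\dot\Phi\,l\cdot\omega\bigr)dx .
\]
The functions $\dot B$ and $iM_1$ are purely imaginary and $l$ is real. Therefore
\begin{equation}\label{ReD}
\Re\dot D=\frac{2\kappa}{\nu_++\nu_-}\,\omega_3\,(I_2\omega_2+I_3\omega_3).
\end{equation}

Since $I_2\ne0$, the right side of \eqref{ReD} takes both signs as $\omega$ varies. Choose $\omega$ so that $\Re(-\dot D/d_n)>0$. The principal $n$th root $z_0$ of $-\dot D/d_n$ then has positive real part. As $\eps\downarrow0$,
\[
\eps^{-1}D(\eps^{1/n}z,\eps)\to d_nz^n+\dot D
\]
locally uniformly in $z$. By Hurwitz's theorem, $D(\cdot,\eps)$ has a zero $\lambda=\eps^{1/n}(z_0+o(1))$.
\end{proof}

\section{Proof of Lemma~\ref{l:unst}}\label{s:max}

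First, some $\cL_k$ has an eigenvalue with positive real part. For $v\ne0$ this is Proposition~\ref{p:long}. In the remaining case $\cos\psi=0$, and $\cK_0=\diag(A^*A,A^*A-\kappa)$. On the space $S\,\mathbb C^2$ the operator $\cL_0$ then has the eigenvalue $\alpha\kappa/(1+\alpha^2)$.

Since $\cL_k$ is strongly continuous in $k$, wave packets show that this eigenvalue lies in the spectrum of $\cL$ on $L^2(\R^3)$. Let $\Lambda>0$ be the supremum of the real parts of that spectrum. As $\cL$ is sectorial, \eqref{grow} follows from \cite[Thm.~1.3.4]{Hen} and Plancherel's theorem. For the same reason the supremum is attained at some $\lambda_*$.

The point $\lambda_*$ lies on the boundary of the spectrum, so it is an approximate eigenvalue. By Plancherel's theorem there are $k_n$ and $u_n\in H^2(\R)$ with $\|u_n\|=1$ and $(\cL_{k_n}-\lambda_*)u_n\to0$. By ellipticity $\|u_n\|_{2,k_n}$ is bounded. Along a subsequence $k_n\to k_*$ and $u_n\rightharpoonup u_*$ in $H^2$. The operators $N_k$ are self-adjoint and strongly continuous, so $\cL_{k_*}u_*=\lambda_*u_*$.

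Suppose that $u_*=0$. Then $u_n\to0$ locally in $H^1$. Put $z_n=(\lambda_*-v\p_x)u_n$, so that $(\alpha+J)z_n+\cH_{k_n}u_n\to0$. Pairing with $z_n$ gives
\[
\alpha\|z_n\|^2+\Lambda\ip{\cH_{k_n}u_n}{u_n}-v\Re\ip{\cH_{k_n}u_n}{\p_xu_n}\to0 .
\]
Integrate the last term by parts. Since $N_k$ commutes with translations, the derivative falls on $T$, on $S^2$ or on $e_\theta$. These derivatives decay at infinity, so the term tends to zero. On the other hand, \eqref{H} and $N_k\ge0$ give $\ip{\cH_{k_n}u_n}{u_n}\ge1-|H|-o(1)$. This is a contradiction. Hence $u_*\ne0$, and $u_*\in H^\infty$ by elliptic regularity.

For \eqref{holder} it suffices to bound $(N_k-N_{k_*})u_*$ in $H^1$. If $k_*\ne0$, the symbol of $N_k$ is Lipschitz in $k$ near $k_*$, uniformly in $\xi$. If $k_*=0$, the symbol of $N_k-N_0$ is $O(|k|/(|\xi|+|k|))$. In this case $u_*$ decays exponentially, by the hyperbolicity shown at the start of Section~\ref{s:planar}, which does not use $v\neq0$. So its Fourier transform is bounded, and the norm is $O(|k|^{1/2})$. \qed

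\section{Estimates for the semigroup: proof of Lemma~\ref{l:st}}\label{s:semi}

Here $\psi=0$. Thus $\beta=1$, $e_\varphi=e_1$, $e_\theta=(0,-T,S)$ and
\[
\cK_k=\cH_k=A^*A+|k|^2+\kappa PN_k .
\]
Write $r=M'=Se_\theta$, so that $\|r\|^2=2$. Let $\nabla_k=(\p_x,ik)$, let $\diver_k$ be the corresponding divergence of a vector field in Cartesian components, and let $\|f\|_*=\|(|k|^2-\p_x^2)^{-1/2}f\|$. Then $\|N_ku\|=\|\diver_ku\|_*\le\|u\|$, and
\begin{equation}\label{div}
\diver_k\bigl(S(qe_\theta+pe_1)\bigr)=(p+ik_2q)S'+ik_3qS^2\qquad(p,q\in\mathbb C).
\end{equation}

\paragraph{Coercivity.}
Let $0<|k|\le1$. Write $u=S(qe_\theta+pe_1)+w$, with both components of $w$ orthogonal to $S$. Then $\|Au\|^2\ge c\|w\|_{H^1}^2$ and $\|N_k(u-w)\|\le\|N_ku\|+\|w\|$. The two terms in \eqref{div} have opposite parity, so they are orthogonal for $\|\cdot\|_*$. Moreover $\|S'\|_*^2\ge c$ and $\|S^2\|_*^2\ge c/|k|$. Hence
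\[
\ip{\cH_ku}u\ge c\bigl(\|w\|_{H^1}^2+|p+ik_2q|^2+|q|^2k_3^2/|k|\bigr)+|k|^2\|u\|^2 .
\]
This also controls $|p|^2$, and therefore
\begin{equation}\label{coer}
\ip{\cH_ku}u\ge c\bigl(\|u-qr\|_{H^1}^2+\gamma(k)\|u\|^2\bigr),\qquad q=\tfrac12\ip ur .
\end{equation}
For $|k|\ge1$ we have simply $\cH_k\ge|k|^2\ge\gamma(k)/2$.

\paragraph{Proof of (a).}
The number $\ip{(\alpha+J)u}u$ has modulus at least $\alpha\|u\|^2$ and argument at most $\arctan(1/\alpha)$ in absolute value. Fix $\theta_0$ with $\pi/2<\theta_0<\pi-\arctan(1/\alpha)$. For $|\arg z|\le\theta_0$ it follows that
\[
\bigl|\ip{(z(\alpha+J)+\cH_k)u}u\bigr|\ge c\,(|z|+\gamma(k))\|u\|^2 .
\]
The same holds for the adjoint, so $\|(z-\cL_k)^{-1}\|\le C/(|z|+\gamma(k))$. By a Neumann series this bound persists in the sector translated to the left by $c\gamma(k)$. The Dunford integral for $e^{t\cL_k}$ now gives (a).

\paragraph{The stiffness of the wall.}
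Let $k=(t^{-1/2}K_2,t^{-3/4}K_3)$ as in (b). Let $r_k$ minimize $\ip{\cH_ku}u$ under the constraint $\ip ur=2$, and call the minimum $2\mu$. Then $\cH_kr_k=\mu r$. We claim that
\begin{equation}\label{mu}
\mu=k_2^2+\frac\kappa{1+\kappa}\frac{k_3^2}{|k_2|}+o(t^{-1}).
\end{equation}

Write a competitor as $u=S(e_\theta-ik_2e_1)+w$ with $\ip wr=0$. By \eqref{div},
\[
\ip{\cH_ku}u=|k|^2\|u\|^2+\cE(w),\qquad\cE(w)=\|Aw\|^2+\kappa\|ik_3S^2+\diver_kw\|_*^2 .
\]
The choice $w=0$ shows that $\mu=O(t^{-1})$. Then \eqref{coer} gives $\|r_k-r\|=O(t^{-1/2})$. So we may restrict to $\|w\|=O(t^{-1/2})$, and for such $w$ we have $|k|^2\|u\|^2=2k_2^2+o(t^{-1})$. Put
\[
\phi=-\frac{ik_3}{(1+\kappa)|k_2|}\,e^{-|k_2x|},\qquad E=\frac{2k_3^2}{(1+\kappa)^2|k_2|}.
\]
Then $\|\nabla_k\phi\|^2=E+o(t^{-1})$ and $\ip{ik_3S^2}\phi=-(1+\kappa)E+o(t^{-1})$. To prove \eqref{mu} we must show that the minimum of $\cE$ is $\kappa(1+\kappa)E+o(t^{-1})$.

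For the lower bound we use $\|f\|_*^2\ge-2\Re\ip f\phi-\|\nabla_k\phi\|^2$. We have
\[
P\nabla_k\phi=g+ik_3S\phi\,e_\theta,\qquad g=-ik_2T\phi\,e_\theta+\phi'e_1 .
\]
The second term of $P\nabla_k\phi$ has norm $O(t^{-1})$. Both components of $g$ are odd, and $\|g\|^2\le E$. Since $A^*A\ge1$ on odd functions,
\[
\cE(w)\ge\|Aw\|^2+2\kappa\Re\ip wg+\kappa(1+2\kappa)E-o(t^{-1})\ge\kappa(1+\kappa)E-o(t^{-1}).
\]

For the upper bound take $w=\kappa T\phi\,(ik_2e_\theta+|k_2|e_1)$. Its components are odd, so $\ip wr=0$, and $\|Aw\|^2=\kappa^2E+o(t^{-1})$. As a Cartesian vector field, $w$ differs from $-\kappa(\phi',ik_2\phi,0)$ by $O(|k_3|)$ in $L^2$. With $\delta_{\rm D}$ the Dirac mass at $0$, we have
\[
\phi''-k_2^2\phi=\frac{2ik_3}{1+\kappa}\,\delta_{\rm D},\qquad S^2=2\delta_{\rm D}+(T-\sgn x)' .
\]
Therefore $ik_3S^2+\diver_kw$ equals $2ik_3\delta_{\rm D}/(1+\kappa)$, up to an error of size $O(|k_3|)=o(t^{-1/2})$ in $\|\cdot\|_*$. As $\|\delta_{\rm D}\|_*^2=1/(2|k|)$, we get $\cE(w)=\kappa^2E+\kappa E+o(t^{-1})$. This proves \eqref{mu}.

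\paragraph{Proof of (b).}
Keep $k$ as above. For $0<s\le t$ let $u(s)=e^{s\cL_k}f$ and $q(s)=\frac12\ip{u(s)}r$. By (a), $\|u(s)\|\le C$ and $\ip{\cH_ku(s)}{u(s)}\le C/s$. So \eqref{coer} gives
\begin{equation}\label{close}
\|u(s)-q(s)r\|_{H^1}\le Cs^{-1/2}.
\end{equation}
Put $\tilde q(s)=\frac1{2\alpha}\ip{(\alpha+J)u(s)}{r_k}$. Since $\ip{Jr}r=0$ and $\|r_k-r\|=O(t^{-1/2})$, we have $\tilde q(s)=q(s)+O(s^{-1/2})$ and $\tilde q(0)=\ell(f)+O(t^{-1/2})$. Moreover
\[
\tilde q\,'(s)=-\frac1{2\alpha}\ip{u(s)}{\cH_kr_k}=-\frac\mu\alpha\,q(s)=-\frac\mu\alpha\,\tilde q(s)+O(t^{-1}s^{-1/2}).
\]
Integration gives $q(t)=e^{-\mu t/\alpha}\ell(f)+O(t^{-1/2})$. By \eqref{mu}, $e^{-\mu t/\alpha}\to\hat G_*(K)$. Together with \eqref{close} this proves (b). \qed

\end{document}
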